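\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmnonumber}{Theorem}
\newtheorem*{pthmA}{Preliminary Version of Theorem A}
\newtheorem*{pthmB}{Preliminary Version of Theorem B}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}
\makeatletter\let\c@equation\c@thm\makeatother
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ep}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Fix}{Fix}

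\begin{document}

\title[Fixed point theory for analytic actions]{Equivariant Fixed Point Theory for Analytic Actions of Noncompact Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a real analytic action of a connected supersolvable Lie group on a compact manifold with nonzero Euler characteristic has a fixed point. In particular, commuting analytic vector fields on such a manifold have a common zero. This was known for surfaces and, for two commuting vector fields, in dimension four. More generally, every essential fixed point class of an analytic equivariant map contains a fixed point of the action. No other connected Lie groups have these properties.
\end{abstract}

\maketitle

\section*{Introduction}

The fixed point invariants of a map with symmetry are usually computed one orbit type at a time. For a finite group, Ponto \cite{Ponto} uses the additivity and multiplicativity of traces to write the equivariant Lefschetz number and Reidemeister trace in terms of Euler characteristics and transfers of orbits. The Lefschetz number decomposes in a similar way for compact Lie groups \cite{LMS,Ulrich}. Every orbit of a torus other than a point has Euler characteristic zero, so a torus action that commutes with a map of nonzero Lefschetz number must have a fixed point.

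This method breaks down when the group is not compact. Orbits need not be locally closed, there may be infinitely many orbit types, and there are no invariant tubular neighborhoods. For the group $\R$ and the identity map the conclusion survives as the Poincar\'e--Hopf theorem. For $\R^2$ it becomes a problem that goes back to Lima \cite{Lima}: must two commuting vector fields on a closed manifold with nonzero Euler characteristic have a common zero?

A real Lie algebra is {\bf supersolvable} if it has a chain of ideals $0=\fg_0\subset\dots\subset\fg_r=\fg$ with $\dim \fg_i=i$. We use the same word for a connected Lie group with such a Lie algebra. Abelian groups, nilpotent groups and connected groups of real triangular matrices are examples. The known results are in low dimensions.

\begin{thmnonumber}
A continuous action of a connected nilpotent Lie group on a compact surface with nonzero Euler characteristic has a fixed point \cite{Lima,Plante}. So does an analytic action of a supersolvable group \cite{HW}.

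Two commuting analytic vector fields on a manifold of dimension at most four have a common zero in every relatively compact open set where one of them has nonzero index \cite{Bonatti}.
\end{thmnonumber}

In this paper we remove the restrictions on the dimension and on the number of vector fields from the analytic statements, and we replace the identity by an arbitrary analytic equivariant map. Throughout, analytic means real analytic.

\begin{pthmA}
Suppose a supersolvable group $G$ acts analytically on a closed manifold $M$ and $f\colon M\to M$ is analytic and equivariant. Then every essential fixed point class of $f$ contains a point fixed by $G$. If $G$ has no fixed points, then $f$ is a uniform limit of maps without fixed points.
\end{pthmA}

\begin{pthmB}
A connected Lie group has a fixed point in each of its analytic actions on compact manifolds with nonzero Euler characteristic if and only if it is supersolvable.
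\end{pthmB}

The precise statements are at the beginnings of Parts 1 and 2. They include local versions, and they show that an action whose orbits all have dimension at least $d$ forces the manifold to have $d$ independent vector fields. Theorem B is an analytic counterpart of Borel's fixed point theorem \cite{Borel}. To our knowledge it was open for $\R^2$ in dimensions greater than four. Related work includes the analysis of analytic actions on surfaces in \cite{Turiel}, the bounds on orbit dimensions in \cite{MT}, and partial results for smooth vector fields in dimension three \cite{ABS,BS}.

The proof keeps the outline of the compact case and changes the meaning of orbit type. To a fixed point $x$ of $f$ we attach the Taylor polynomials of $f$ and of the vector fields in all coordinate systems centered at $x$. These form one orbit of a finite dimensional Lie group, and we stratify $\Fix(f)$ according to this orbit. Up to $O(n)$-homotopy each stratum in the space of polynomials is a compact homogeneous space. Its isotropy group fixes the directions of the action, and these directions are tangent to the stratum. This extra fixed direction is what equivariant obstruction theory needs in order to remove the stratum. Stratifications by orbits of jets are familiar from singularity theory and from Gromov's work on rigid structures \cite{Gromov}. The work here lies in passing from one stratum to the next using only finitely many derivatives.

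The first two sections collect preliminaries. Theorem A is proved in Part 1. In Part 2 we prove Theorem B and give the consequences for Nielsen numbers.

\begin{rmk}
Analyticity is used to replace $f$ near a stratum by a Taylor polynomial and to make the induction stop. It cannot be dropped, since the orientation preserving affine group of the line acts on $S^2$ without fixed points by nonanalytic transformations \cite{Lima,Plante}. We do not settle Lima's problem for commuting $C^\infty$ vector fields.
\end{rmk}

\section{Definable sets}\label{sec:definable}

A subset of a Euclidean space is {\bf definable} if it is globally subanalytic, and a map is definable if its graph is. Semialgebraic sets are definable, and so is the restriction to a closed ball of a function that is analytic near the ball. A set described by a first order formula in definable sets is definable. We use the following standard facts \cite{vdD,vdDM}.

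\begin{enumerate}
\item A definable set is a finite disjoint union of connected definable analytic submanifolds. For each finite $r$, a definable map on a definable $C^r$ manifold is $C^r$ on a dense open definable subset.
\item If $Y$ is nonempty and definable then $\dim(\overline Y\setminus Y)<\dim Y$. If all nonempty fibers of a definable map have dimension $o$, the dimension of the source is $o$ more than that of the image. For a definable $C^1$ map, the points where the rank is less than $e$ have image of dimension less than $e$.
\item The classes of a definable equivalence relation are the fibers of a definable map.
\item A definable set is definably homeomorphic to a finite union of open simplices, compatibly with finitely many given definable subsets.
\item (Hardt triviality.) Given a continuous definable map $Y\to B$ and finitely many definable subsets of $Y$, there is a finite definable partition of $B$ over each part of which the map and the subsets are simultaneously products.
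\end{enumerate}

We also need the \L ojasiewicz inequality with an exponent that does not depend on a parameter.

\begin{lem}\cite[5.2]{vdDM}\label{lem:exponent}
If $\phi\colon[1,\infty)\times(0,1)\to(0,\infty)$ is definable, there is an integer $N$ so that for each $R$ we have $\phi(R,\eta)>\eta^N$ for all sufficiently small $\eta$.
\end{lem}

\section{Spaces with an action of the orthogonal group}\label{sec:compact}

Let $K=O(n)$. We say a $K$-space is {\bf compressible} if its identity map is $K$-homotopic to a map whose image is one orbit.

We use two classical theorems. The first is due to Mostow \cite{Mostow}. Suppose a Lie group $\Gamma$ and a closed subgroup $H$ have finitely many components, and a maximal compact subgroup $K$ of $\Gamma$ contains a maximal compact subgroup $L$ of $H$. Then $\Gamma/H$ is a $K$-vector bundle over $K/L$, and so it is compressible. The second is the covering homotopy theorem of Palais \cite[II.7.3]{Bredon}. If $Y$ is a metrizable $K$-space, a homotopy of the identity of $Y/K$ that preserves orbit types lifts to a $K$-homotopy of the identity of $Y$.

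\begin{lem}\label{lem:compress}
Let $\Gamma$ be a semialgebraic Lie group with maximal compact subgroup $K$. Suppose $\Gamma$ acts continuously and semialgebraically on a Euclidean space and $K$ acts linearly. If $S$ is a $\Gamma$-invariant definable submanifold of dimension $e$, there are finitely many disjoint open $\Gamma$-invariant definable subsets of $S$ that are compressible and whose union has complement of dimension less than $e$.
\end{lem}

\begin{proof}
Let $\beta$ be a definable map on $S$ whose fibers are the $\Gamma$-orbits. After removing an invariant set of smaller dimension and treating finitely many open pieces separately, we may assume $\beta$ is continuous and all orbits have the same dimension $o$. Then $\beta(S)$ has dimension $e-o$.

Invariant polynomials identify $S/K$ with a definable set. There are finitely many $K$-orbit types and each determines a definable subset. Apply Hardt triviality to $S/K\to\beta(S)$ and these subsets, and triangulate $\beta(S)$ compatibly with the resulting partition. The preimages in $S$ of the open simplices of dimension $e-o$ are open and $\Gamma$-invariant, and the rest of $S$ has dimension less than $e$.

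Let $\Delta$ be one of these simplices. A contraction of $\Delta$ gives a homotopy of $\beta^{-1}(\Delta)/K$ that preserves orbit types. Its lift deforms $\beta^{-1}(\Delta)$ into a single $\Gamma$-orbit. This orbit is locally closed and its stabilizers have finitely many components, since both are semialgebraic. After moving the base point, a maximal compact subgroup of the stabilizer lies in $K$. So the orbit is compressible by Mostow's theorem.
\end{proof}

Let $V_d$ be the $K$-space of $d$-tuples of linearly independent vectors in $\R^n$. In particular $V_1=\R^n\setminus 0$.

\begin{lem}\label{lem:extend}
Let $B$ be a metrizable $K$-space that is a disjoint union of open compressible subspaces, and let $\cN\subset B\times\R^n$ be a $K$-invariant subbundle. Suppose that for each $b\in B$ the stabilizer $K_b$ fixes $d$ independent vectors orthogonal to $\cN_b$. Then every $K$-map from the sphere bundle $S(\cN)$ to $V_d$ extends to a $K$-map on the disk bundle $D(\cN)$.
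\end{lem}

\begin{proof}
First suppose $B$ is the orbit of $b$ and let $L=K_b$. We must extend an $L$-map $S(\cN_b)\to V_d$. The sphere $S(\cN_b)$ is an $L$-CW complex \cite{Illman}, and a cell $L/H\times D^j$ has $j<\dim\cN_b^H$. The fixed set $V_d^H$ is the space of independent $d$-tuples in $(\R^n)^H$. This vector space has dimension at least $\dim\cN_b^H+d$, so $V_d^H$ is $j$-connected. By induction over the cells, the map is $L$-homotopic to the constant map at a point of $V_d^L$. So it extends. If $\cN_b=0$ we just use the constant map.

In general we may assume $B$ is compressible. A homotopy that compresses $B$ is covered by a homotopy of equivariant isometric bundle maps of $\cN$. So the given map is $K$-homotopic to the pullback of its restriction over one orbit. This pullback extends, and the existence of an extension depends only on the homotopy class.
\end{proof}

\part{Equivariant maps}

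A map $f$ {\bf commutes} with a Lie algebra $\fg$ of vector fields if $df(X(y))=X(f(y))$ for all $X\in\fg$ and all $y$ in the domain of $f$.

\begin{thmA}
Let $\fg$ be a supersolvable Lie algebra of analytic vector fields on an analytic manifold $M$. Let $U\subset M$ be open and let $f\colon U\to M$ be an analytic map that commutes with $\fg$ and has compact fixed point set $F$. Suppose $\fg$ has no common zero in $F$. Then there are arbitrarily small homotopies, stationary outside any given neighborhood of $F$, from $f$ to a map without fixed points. In particular, the fixed point index of $f$ is zero.
\end{thmA}

We keep this notation for the rest of Part 1 and let $n=\dim M$. We will construct a nonzero vector at each point near $F$ from a Taylor polynomial at that point and a small parameter. In \S\ref{sec:partial} we describe rules that do this away from a closed subset of $F$. In \S\ref{sec:stratum} and \S\ref{sec:extension} we show this subset can always be made smaller.

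\section{Frames and jets}\label{sec:frames}

Choose a basis $X_1,\dots,X_r$ of $\fg$ so that $X_1,\dots,X_i$ span an ideal for each $i$. Let $A$ be the group of lower triangular $r\times r$ matrices with positive diagonal entries. Fix a Riemannian metric on $M$.

Cover $F$ by the interiors of finitely many closed coordinate balls $D\subset U$, so that each $D$ lies together with $f(D)$ in an analytic chart. We use these charts to regard $D$ and $f(D)$ as subsets of $\R^n$. A subset of $F$ is called definable if it is definable in each ball.

\begin{defn}
A {\bf frame} with {\bf center} $y\in U$ is a pair $p=(\kappa,b)$. Here $b\in A$, and $\kappa$ is a smooth map to $\R^n$, defined near $y$ and $f(y)$, with $\kappa(y)=0$ and $d\kappa_y$ invertible. The {\bf data} of $p$ is the germ at $0$ of
\[
\cD_p=\bigl(\kappa f\kappa^{-1}-\id,\ \kappa_*Y_1,\dots,\kappa_*Y_r\bigr),\qquad Y_i=\sum_j b_{ij}X_j,
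\]
where $\kappa^{-1}$ is the local inverse at $y$. The {\bf jet} $j^k(p)$ is the Taylor polynomial of degree $k$ of $\cD_p$ at $0$.
\end{defn}

Jets lie in the vector space $J^k$ of tuples $q=(q^0,\dots,q^r)$ of polynomial maps $\R^n\to\R^n$ of degree at most $k$. The group $K$ acts on frames by composition with $\kappa$ and on $J^k$ by conjugation, and $j^k$ is equivariant. Fix a $K$-invariant Euclidean norm on $J^k$ with $|q^0(0)|\le|q|$. We write $q_{[k]}$ for the truncation of $q$ to degree $k$ and $\tau_uq$ for the polynomial $q(u+{-})$.

We say frames $p_i$ {\bf converge} to a frame $p$ centered at $x\in F$ if the centers converge to $x$, the matrices converge, and $\kappa_i\to\kappa$ in the $C^\infty$ topology on a fixed neighborhood of $x$. Then $\cD_{p_i}\to\cD_p$ in the $C^\infty$ topology near $0$. We only use $\kappa$ and $\kappa_i$ on a small neighborhood of $x$, where they are coordinate systems.

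For small $u\in\R^n$, the {\bf translate} $p+u=(\kappa-u,b)$ is a frame centered at $\kappa^{-1}(u)$ with data $\cD_p(u+{-})$. By Taylor's theorem, for $k\le l$,
\begin{equation}\label{eq:taylor}
j^k(p+u)=\bigl(\tau_uj^l(p)\bigr)_{[k]}+O\bigl(|u|^{l-k+1}\bigr).
\end{equation}
This estimate is uniform along a convergent sequence of frames.

Frames centered in $F$ have jets in $J_0^k=\{q\in J^k\mid q^0(0)=0\}$. Let $\Gamma_k$ be the product of $A$ with the group of $(k+1)$-jets of diffeomorphisms of $(\R^n,0)$. It acts analytically and semialgebraically on $J^k_0$ by changes of basis and of coordinates. Its maximal compact subgroup is $K$. This is where supersolvability matters, since $A$ has no nontrivial compact subgroups.

For $x\in F$, the jets of all frames centered at $x$ form a single $\Gamma_k$-orbit $O_k(x)$. For a $\Gamma_k$-invariant set $Z\subset J^k_0$ let
\[F(Z)=\{x\in F\mid O_k(x)\subset Z\}.\]
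This set is closed if $Z$ is closed, and definable if $Z$ is definable.

\begin{lem}\label{lem:invariant}
The set $F(Z)$ is invariant under the local flow of each $X\in\fg$.
\end{lem}

\begin{proof}
The flow $\gamma$ of $X$ for a short time commutes with $f$, so it preserves $F$. By the choice of basis, $\gamma_*X_i=\sum_j a_{ij}X_j$ for some $a\in A$. The frames $(\kappa,b)$ at $x$ and $(\kappa\gamma^{-1},ba)$ at $\gamma(x)$ have the same data, so $O_k(\gamma(x))=O_k(x)$.
\end{proof}

To use the results of \S\ref{sec:definable} we need a finite dimensional family of frames. Call a frame centered in a ball $D$ {\bf polynomial} if $\kappa$ is a polynomial of degree at most $2k+3$ in the coordinates of $D$. The polynomial frames form a definable set on which $j^k$ is definable and continuous. The next lemma is a form of two point interpolation; compare \cite{Kergin}.

\begin{lem}\label{lem:poly}
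Suppose frames $p_i$ converge to a frame centered at a point of $F$ in the interior of $D$. Then, for large $i$, there are polynomial frames with the same centers and the same $k$-jets, and these also converge.
\end{lem}

\begin{proof}
Drop the index, and let $y$ be the center, $z=f(y)$ and $\delta=|z-y|$. Then $\delta\to0$. The jet $j^k(p)$ depends only on $b$ and the $(k+1)$-jets of $\kappa$ at $y$ and $z$.

Let $T$ be the Taylor polynomial of $\kappa$ of degree $2k+3$ at $y$. If $\delta=0$, replace $\kappa$ by $T$. Otherwise let $\ell(u)=\langle u-y,z-y\rangle/\delta^2$, and let $Q$ be the Taylor polynomial of degree $k+1$ at $z$ of $(\kappa-T)\ell^{-k-2}$. Then $T+\ell^{k+2}Q$ has the same $(k+1)$-jets as $\kappa$ at $y$ and $z$. The derivatives of order $j$ of $(\kappa-T)\ell^{-k-2}$ at $z$ are $O(\delta^{2k+4-j})$, so the coefficients of $Q$ are $O(\delta^{k+3})$. Those of $\ell^{k+2}$ are $O(\delta^{-k-2})$. So $\ell^{k+2}Q\to0$, while $T$ converges.
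\end{proof}

\section{Partial solutions}\label{sec:partial}

\begin{defn}\label{def:partial}
A {\bf partial solution} of order $k$ consists of a closed $\Gamma_k$-invariant definable set $Z\subset J^k_0$, an open $K$-invariant definable set $\Omega\subset J^k\times(0,1)$, and a continuous $K$-equivariant map $w\colon\Omega\to\R^n\setminus0$ with the following properties. We call $C=F(Z)$ the {\bf singular set}.
\begin{enumerate}
\item[(i)] If $|q^0(0)|^2>\ep$, then $(q,\ep)\in\Omega$ and $w(q,\ep)=q^0(0)$.
\item[(ii)] If frames $p_i$ converge to a frame centered in $F\setminus C$ and $\ep_i\to0$, then $(j^k(p_i),\ep_i)\in\Omega$ for large $i$.
\end{enumerate}
\end{defn}

The map $w$ is not required to be definable. There is a partial solution with singular set $F$, given by $Z=J_0^k$, $\Omega=\{q^0(0)\neq0\}$ and $w=q^0(0)$.

\begin{lem}\label{lem:done}
If there is a partial solution with empty singular set, then the conclusion of Theorem A holds.
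\end{lem}

\begin{proof}
Let $V\subset U$ be a small compact neighborhood of $F$, and let $\xi_0(y)=\exp_y^{-1}f(y)$ for $y\in V$. An isometry $\iota\colon\R^n\to T_yM$ determines the frame $p_\iota=(\iota^{-1}\exp_y^{-1},1)$.

For small $\ep$ we have $(j^k(p_\iota),\ep)\in\Omega$ for all $\iota$ over $V$. Otherwise there would be a sequence of exceptions with $\ep\to0$. By (i) a subsequence of these frames would converge to a frame centered in $F$, and this contradicts (ii).

By equivariance, $\xi_1(y)=\iota\, w(j^k(p_\iota),\ep)$ is independent of $\iota$. It is a continuous vector field on $V$ with no zeros, and it agrees with $\xi_0$ where $|\xi_0|^2>\ep$. After multiplying by a positive function we may also assume $|\xi_1|^2\le\ep$ where $|\xi_0|^2\le\ep$. For small $\ep$ the latter set lies in the interior of $V$, and $\exp((1-t)\xi_0+t\xi_1)$ is the required homotopy.
\end{proof}

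Near the singular set a partial solution can only degenerate at a polynomial rate.

\begin{lem}\label{lem:power}
For each partial solution there is an integer $N\geq1$ with the following property. Suppose frames $p_i$ converge to a frame centered in $C$, and let $\rho_i$ be the distance from the center of $p_i$ to $C$. Then for large $i$
\begin{enumerate}
\item[(a)] $\dist(j^k(p_i),Z)\geq\rho_i^N$, and
\item[(b)] $(q,\ep)\in\Omega$ whenever $0<\ep\le\rho_i^N$ and $|q-j^k(p_i)|\le\ep^N$.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma \ref{lem:poly} we may assume the frames are polynomial frames for one ball $D$, with the limit centered in its interior. At the cost of increasing $N$ by one, we may measure the distance to $C\cap D$ in the coordinates of $D$.

Let $P_R$ be the set of polynomial frames for which the coefficients of $\kappa$ and the norms of $d\kappa_y^{-1}$, $b$ and $b^{-1}$ are at most $R$, and $|\kappa(f(y))|\geq|f(y)-y|/R$. These sets are compact and form a definable family. Our sequence eventually lies in some $P_R$. Let $P_{R,\eta}\subset P_R$ consist of the frames whose center is at distance at least $\eta$ from $C\cap D$.

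A frame in $P_R$ has $q^0(0)=0$ only if its center is in $F$. So $j^k(P_{R,\eta})$ has positive distance from $Z$. By (i), (ii) and compactness, there is $\ep_0>0$ with $j^k(P_{R,\eta})\times(0,\ep_0)\subset\Omega$. The distance and the largest such $\ep_0$ are definable functions of $(R,\eta)$; we cap both at $1$. By Lemma \ref{lem:exponent} there is an $N_1\geq1$ so that, for each $R$, both exceed $\eta^{N_1}$ for small $\eta$. This gives (a).

It also shows that for small $\ep$ the compact set $j^k(P_{R,\ep^{1/N_1}})$ lies in the open set $\{q\mid(q,\ep)\in\Omega\}$. Its distance from the complement is a definable function of $(R,\ep)$ that is positive for small $\ep$. By Lemma \ref{lem:exponent} again, there is an $N_2$ so that for each $R$ this distance exceeds $\ep^{N_2}$ for small $\ep$. Since $\rho_i\to0$, this gives (b) for $N\geq\max(N_1,N_2)$.
\end{proof}

\section{A generic stratum}\label{sec:stratum}

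In this section and the next, fix a partial solution of order $k$ with $C\neq\emptyset$, and let $N$ be as in Lemma \ref{lem:power}. Put
\[m=N(N+1),\qquad l=k+m,\qquad \Sigma=\bigcup_{x\in C}O_l(x)\subset J^l_0,\qquad e=\dim\Sigma.\]

The {\bf tangent cone} at $0$ of a subset of $\R^n$ is the set of limits of sequences $t_iu_i$, where $t_i>0$ and the $u_i$ are points of the subset tending to $0$.

\begin{lem}\label{lem:cone}
If $p=(\kappa,b)$ is centered in $C$, the tangent cone of $\kappa(C)$ at $0$ depends only on $s=j^l(p)$. This cone $\cT_s$ contains the span of $s^1(0),\dots,s^r(0)$.
\end{lem}

\begin{proof}
Let $p'=(\kappa',b')$ be another frame centered in $C$ with jet $s$. If $u\in\kappa(C)$ is small then $j^k(p+u)\in Z$. By \eqref{eq:taylor}, $j^k(p'+u)$ is within $O(|u|^{m+1})$ of $Z$. Lemma \ref{lem:power}(a) gives $\dist(u,\kappa'(C))^N=O(|u|^{m+1})$, so this distance is $o(|u|)$. By symmetry the cones agree. The second statement follows from Lemma \ref{lem:invariant}.
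\end{proof}

The cones $\cT_s$ form a definable family, and $\Gamma_l$ permutes them through the linear parts of the coordinate changes.

A {\bf patch} is a connected definable analytic submanifold that is contained in $F$ and in one of the balls $D$. For a patch $c$ we have a definable analytic map
\[\Psi_c\colon c\times\Gamma_l\to J^l_0,\qquad \Psi_c(x,\gamma)=\gamma\cdot j^l(\id-x,1).\]
Its image is the union of the $O_l(x)$ for $x\in c$, and its rank at $(x,\gamma)$ does not depend on $\gamma$.

\begin{prop}\label{prop:stratum}
There is a $\Gamma_l$-invariant definable set $S\subset\Sigma$ with $\dim(\overline\Sigma\setminus S)<e$ and the following properties.
\begin{enumerate}
\item[(S1)] $S$ is a $C^3$ submanifold of dimension $e$ and is open in $\overline\Sigma$.
\item[(S2)] For $s\in S$ the cone $\cT_s$ is a linear subspace, and it is a $C^3$ function of $s$.
\item[(S3)] Each $x\in F(S)$ lies in a patch $c\subset C$ so that $\Psi_c$ is a submersion to $S$ near $\{x\}\times\Gamma_l$.
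\item[(S4)] $S$ is a finite disjoint union of open compressible subspaces.
\end{enumerate}
\end{prop}

\begin{proof}
Each of the first three conditions holds after we remove the closure of an invariant definable set of dimension less than $e$. For (S1), remove the points near which $\overline\Sigma$ is not an $e$-dimensional $C^3$ submanifold contained in $\Sigma$.

The points near which $C$ is a submanifold are dense in $C$. So $\cT_s$ is linear on a dense definable subset of $\Sigma$, and it is $C^3$ away from a set of smaller dimension. Both exceptional sets are invariant. This gives (S2).

For (S3), write $C$ as a finite union of patches $c$ and remove the images of the points where $\Psi_c$ has rank less than $e$. Finally apply Lemma \ref{lem:compress}.
\end{proof}

For $s\in S$ let $\cN_s$ be the orthogonal complement of $\cT_s$ in $\R^n$. These spaces form a $K$-vector bundle $\cN$ over $S$. The next lemma says that a displacement normal to $C$ is detected by the $l$-jet to first order. It is a quantitative relative of Seidenberg's theorem that derivations preserve radicals \cite{Seidenberg}.

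\begin{lem}\label{lem:transverse}
Let $p$ be a frame centered in $F(S)$ and let $s=j^l(p)$. If $v\in\R^n$ and the vector $\frac{d}{dt}\big|_{t=0}\,j^l(p+tv)$ is tangent to $S$, then $v\in\cT_s$.
\end{lem}

\begin{proof}
Work in the coordinates of $p$, so its data is $(f-\id,Y_1,\dots,Y_r)$. The derivative of the data along a smooth path of frames through $p$ has the form
\[\dot\cD(\xi,a)=\Bigl(df\cdot\xi-\xi\circ f,\ \ \bigl([\xi,Y_i]+\textstyle\sum_j a_{ij}Y_j\bigr)_{i}\Bigr).\]
Here $a$ is in the Lie algebra of $A$, and $\xi$ is a vector field whose value $\xi(0)$ is the velocity of the center. This expression is linear in $(\xi,a)$. The path $p+tv$ has $\xi=v$ and $a=0$.

By (S3), every vector tangent to $S$ at $s$ comes from a path of frames centered in $C$. Subtracting, we find a pair $(\xi,a)$ with
\[\dot\cD(\xi,a)(u)=O(|u|^{l+1})\qquad\text{and}\qquad v-\xi(0)\in\cT_s.\]
Since $\cT_s$ is linear, it is enough to show $\xi(0)\in\cT_s$.

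Let $\phi_t$ be the flow of $\xi$ and let $p_t=(\phi_{-t}\kappa,\exp(ta)b)$. The center of $p_t$ has coordinates $\phi_t(0)$. The derivative of $\cD_{p_t}$ with respect to $t$ is the product of $\dot\cD(\xi,a)\circ\phi_t$ with a smooth matrix valued function. Indeed, its first component is
\[(d\phi_{-t}\circ f\circ\phi_t)\cdot\bigl((df\cdot\xi-\xi\circ f)\circ\phi_t\bigr),\]
and the others are obtained from those of $\dot\cD(\xi,a)$ by applying $\phi_t^*$ and $\exp(ta)$. Since $\phi_t(0)=O(t)$, the $k$-jet at $0$ of this derivative is $O(|t|^{m+1})$. Therefore $j^k(p_t)=j^k(p)+O(|t|^{m+2})$.

Now $j^k(p)\in Z$, so Lemma \ref{lem:power}(a) shows the distance from $\phi_t(0)$ to $\kappa(C)$ is $o(t)$. Hence $\xi(0)\in\cT_s$.
\end{proof}

We will replace $C$ by $C'=C\setminus F(S)$. This need not lower the dimension, so we use a finer measure. The {\bf complexity} of a definable subset of $F$ is the lexicographically least tuple $(e_n,\dots,e_0)$ for which the subset is contained in a union of patches, $e_j$ of them of dimension $j$. The lexicographic order on these tuples is a well ordering.

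\begin{lem}\label{lem:complexity}
The complexity of $C'$ is less than that of $C$.
\end{lem}

\begin{proof}
Choose a cover of $C$ by patches that realizes its complexity. Each patch $c$ in it has $\dim(c\cap C)=\dim c$, since otherwise it could be replaced by patches of smaller dimension.

Because $c$ is connected and $\Psi_c$ is analytic, the rank of $\Psi_c$ is maximal over a dense open subset of $c$. So the dimension of $\Psi_c(c'\times\Gamma_l)$ is the same for all definable $c'\subset c$ with $\dim c'=\dim c$. For at least one patch $c$ in the cover this dimension is $e$, since the sets $\Psi_c((c\cap C)\times\Gamma_l)$ cover $\Sigma$.

The image of $(c\cap C')\times\Gamma_l$ lies in $\overline\Sigma\setminus S$, which has dimension less than $e$. Hence $\dim(c\cap C')<\dim c$. So in the cover of $C'$ we can replace $c$ by patches of smaller dimension.
\end{proof}

\section{Extending a partial solution}\label{sec:extension}

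For $s\in S$ and $v\in\cN_s$ define the {\bf model jet}
\[\mu(s,v)=(\tau_vs)_{[k]}\in J^k.\]
This map is definable and $K$-equivariant. We first show that the jet of a frame near $F(S)$ is very close to a model jet, and that the model can be read off from a jet of higher order.

\begin{lem}\label{lem:coordinates}
There is an open $K$-invariant definable set $W\subset J^{l+m}$ with continuous definable $K$-maps $\sigma\colon W\to S$ and $\nu\colon W\to\R^n$, satisfying $\nu(q)\in\cN_{\sigma(q)}$, with the following property. Suppose frames $p_i$ converge to a frame $p$ centered in $F(S)$. Let $q_i=j^{l+m}(p_i)$ and $\rho_i=\dist(0,\kappa_i(C))$. Then $q_i\in W$ for large $i$, $\sigma(q_i)\to j^l(p)$, and
\[|\nu(q_i)|=\rho_i+O(\rho_i^2),\qquad (q_i)_{[k]}=\mu\bigl(\sigma(q_i),\nu(q_i)\bigr)+O(\rho_i^{m+1}).\]
\end{lem}

\begin{proof}
Let $\pi$ be the nearest point retraction onto $S$. It is definable, equivariant and $C^2$ on an open $K$-invariant definable neighborhood of $S$ in $J^l$. For $q\in J^{l+m}$ and $v\in\R^n$ put $z=(\tau_{-v}q)_{[l]}$ and, where $\pi(z)$ is defined,
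\[E(q,v)=|z-\pi(z)|^2+|\mathrm{pr}_{\pi(z)}v|^2.\]
Here $\mathrm{pr}_s$ is the orthogonal projection onto $\cT_s$.

Let $W$ be the set of those $q$ for which there is an $\eta>0$ so that $E(q,-)$ is defined and has positive definite Hessian on the ball $|v|\le\eta$, and has a critical point in the interior of this ball. By strict convexity the critical point $v(q)$ is unique and does not depend on $\eta$. The set $W$ is open, and $v(q)$ is continuous, definable and equivariant. Let $\sigma(q)$ be the value of $\pi(z)$ at $v(q)$, and let $\nu(q)$ be the projection of $v(q)$ to $\cN_{\sigma(q)}$.

Let $q_\infty=j^{l+m}(p)$ and $s=j^l(p)$. Then $E(q_\infty,0)=0$. A vector in the kernel of the Hessian of $E(q_\infty,-)$ at $0$ lies in $\cN_s$, by the second term of $E$. It lies in $\cT_s$ by the first term and Lemma \ref{lem:transverse}. So the Hessian is positive definite. It follows that $q_\infty\in W$ and $\sigma(q_\infty)=s$. It also follows that there is a constant $c_0>0$ with
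\begin{equation}\label{eq:convex}
E(q,v)\geq c_0\,|v-v(q)|^2
\end{equation}
for all $(q,v)$ near $(q_\infty,0)$.

Let $-v_i$ be a point of $\kappa_i(C)$ nearest to $0$, so $|v_i|=\rho_i\to0$. The jets $s_i=j^l(p_i-v_i)$ lie in $\Sigma$ and tend to $s$, so they lie in $S$ for large $i$. Since $-v_i$ is a nearest point and the tangent cone there is the linear space $\cT_{s_i}$, we have $v_i\in\cN_{s_i}$. By \eqref{eq:taylor},
\[(\tau_{-v_i}q_i)_{[l]}=s_i+O(\rho_i^{m+1}),\qquad (q_i)_{[k]}=\mu(s_i,v_i)+O(\rho_i^{m+1}).\]
The first equation gives $E(q_i,v_i)=O(\rho_i^{2m+2})$. By \eqref{eq:convex}, $v(q_i)=v_i+O(\rho_i^{m+1})$. Then $\sigma(q_i)=s_i+O(\rho_i^{m+1})$ and $\nu(q_i)=v_i+O(\rho_i^{m+1})$, and the claims follow.
\end{proof}

Next we show the given partial solution is defined on small spheres of model jets.

\begin{lem}\label{lem:model}
There is a continuous definable $K$-invariant function $\theta\colon S\to(0,1]$ so that $(\mu(s,v),\ep^{N+1})\in\Omega$ whenever $v\in\cN_s$ and $0<|v|=\ep<\theta(s)$.
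\end{lem}

\begin{proof}
Let $Y\subset S\times(0,1)$ be the definable invariant set of pairs $(s,\ep)$ for which the conclusion fails for some $v\in\cN_s$ of length $\ep$. It is enough to show that no point $(s,0)$ with $s\in S$ is in the closure of $Y$. Then we can let $\theta(s)$ be the minimum of $1$ and the distance from $(s,0)$ to $Y$.

Suppose $s_i\to s$ in $S$, $v_i\in\cN_{s_i}$ and $|v_i|=\ep_i\to0$. By (S3) there are frames $p_i$ centered in $C$ with $j^l(p_i)=s_i$ that converge to a frame $p$ with jet $s$. The frames $p_i+v_i$ also converge to $p$. Let $\rho_i$ be the distance from the center of $p_i+v_i$ to $C$.

By Lemma \ref{lem:transverse} and (S1), the distance from $j^l(p_i+v_i)$ to $\Sigma$ is at least a constant multiple of $\ep_i$. Translating the frame to a nearest point of $C$ shows this distance is $O(\rho_i)$. So $\rho_i$ is at least a constant multiple of $\ep_i$, and $\ep_i^{N+1}\le\rho_i^N$ for large $i$. By \eqref{eq:taylor},
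\[|\mu(s_i,v_i)-j^k(p_i+v_i)|=O(\ep_i^{m+1}),\]
which is less than $(\ep_i^{N+1})^N$ for large $i$. Lemma \ref{lem:power}(b) gives $(\mu(s_i,v_i),\ep_i^{N+1})\in\Omega$.
\end{proof}

\begin{prop}\label{prop:step}
There is a partial solution of order $l+m$ with singular set $C'=C\setminus F(S)$.
\end{prop}

\begin{proof}
Let $Z'\subset J^{l+m}_0$ be the preimage of $\overline\Sigma\setminus S$ under truncation. It is closed, invariant and definable. Since $Z$ is closed, $\overline\Sigma$ truncates into $Z$. So $F(\overline\Sigma)=C$ and $F(Z')=C'$.

The $K$-space $B=\{(s,\ep)\mid s\in S,\ 0<\ep<\theta(s)\}$ is homeomorphic to $S\times(0,1)$. By (S4) it is a disjoint union of open compressible subspaces. The stabilizer of $s$ in $K$ fixes the vectors $s^1(0),\dots,s^r(0)$. These are orthogonal to $\cN_s$ by Lemma \ref{lem:cone}, and they are not all zero since $\fg$ has no common zero in $F$. By Lemmas \ref{lem:model} and \ref{lem:extend} there is a continuous equivariant map
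\[\hat w(s,v,\ep)\in\R^n\setminus0,\qquad (s,\ep)\in B,\quad v\in\cN_s,\quad|v|\le\ep,\]
that equals $w(\mu(s,v),\ep^{N+1})$ when $|v|=\ep$.

For $q\in J^{l+m}$ write $\bar q=q_{[k]}$, and for $q\in W$ abbreviate $\sigma=\sigma(q)$ and $\nu=\nu(q)$. Let $\Omega_{\mathrm{in}}$ be the set of $(q,\ep)\in W\times(0,1)$ satisfying these conditions:
\begin{itemize}
\item $\ep<\theta(\sigma)$ and $\dist(\bar q,Z)^2<\ep$;
\item either $|\nu|<\ep$, or $(q',\ep^{N+1})\in\Omega$ for every $q'$ on the segment from $\mu(\sigma,\nu)$ to $\bar q$.
\end{itemize}
This set is open, definable and $K$-invariant. On it define
\[
w'(q,\ep)=\begin{cases}
\hat w(\sigma,\nu,\ep)&\text{if }|\nu|\le\ep,\\
w\bigl((1-\lambda)\mu(\sigma,\nu)+\lambda\bar q,\ \ep^{N+1}\bigr)&\text{if }|\nu|=(1+\lambda)\ep,\ 0\le\lambda\le1,\\
w(\bar q,\ep^{N+1})&\text{if }|\nu|\geq2\ep.
\end{cases}
\]
Let $\mathcal R$ be the closure in $J^{l+m}\times(0,1)$ of $\Omega_{\mathrm{in}}\cap\{|\nu|\le2\ep\}$, and put
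\[\Omega_{\mathrm{out}}=\{(q,\ep)\mid(\bar q,\ep^{N+1})\in\Omega\}\setminus\mathcal R.\]
On this open set define $w'(q,\ep)=w(\bar q,\ep^{N+1})$. The two definitions agree where both apply. So $w'$ is a continuous equivariant map from the open definable set $\Omega'=\Omega_{\mathrm{in}}\cup\Omega_{\mathrm{out}}$ to $\R^n\setminus0$.

On $\mathcal R$ we have $|q^0(0)|^2\le\dist(\bar q,Z)^2\le\ep$. So condition (i) for $w'$ follows from condition (i) for $w$.

For (ii), let frames $p_i$ converge to a frame centered at $x\in F\setminus C'$, let $\ep_i\to0$, and put $q_i=j^{l+m}(p_i)$. If $x\notin C$, then $\dist(\bar q_i,Z)$ is bounded below. So $(q_i,\ep_i)\in\Omega_{\mathrm{out}}$ for large $i$, by (ii) for $w$.

Now suppose $x\in F(S)$. By Lemma \ref{lem:coordinates}, $q_i\in W$ for large $i$, and $|\nu(q_i)|$ is comparable to the distance $\rho_i$ from the center of $p_i$ to $C$. In particular, for large $i$,
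\[|\nu(q_i)|\geq\ep_i\quad\text{implies}\quad\ep_i^{N+1}\le\rho_i^N.\]
There are two cases for each large $i$.

If $|\nu(q_i)|>2\ep_i$, then $(q_i,\ep_i)\notin\mathcal R$, since $\nu$ is continuous on the open set $W$. Lemma \ref{lem:power}(b) then shows $(q_i,\ep_i)\in\Omega_{\mathrm{out}}$.

If $|\nu(q_i)|\le2\ep_i$, then $\dist(\bar q_i,Z)=O(\rho_i)=O(\ep_i)$, and $\theta(\sigma(q_i))$ is bounded below. So the first condition defining $\Omega_{\mathrm{in}}$ holds. The segment in the second condition has length $O(\ep_i^{m+1})$, which is less than $(\ep_i^{N+1})^N$. So when $|\nu(q_i)|\geq\ep_i$ that condition follows from Lemma \ref{lem:power}(b). Hence $(q_i,\ep_i)\in\Omega_{\mathrm{in}}$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Among the partial solutions of all orders, choose one whose singular set has least complexity. By Proposition \ref{prop:step} and Lemma \ref{lem:complexity} this singular set is empty. Lemma \ref{lem:done} completes the proof.
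\end{proof}

\part{Common zeros}

We now apply Part 1 to the identity map and to flows. An analytic action of a connected Lie group gives a Lie algebra of analytic vector fields whose common zeros are the fixed points. Quotients of supersolvable Lie algebras are supersolvable. So the following statement, together with Proposition \ref{prop:sharp}, contains the version of Theorem B in the introduction.

\begin{thmB}
Let $\fg$ be a supersolvable Lie algebra of analytic vector fields on an analytic manifold $M$.
\begin{enumerate}
\item If $M$ is closed and the values of $\fg$ span at least $d$ dimensions at every point, then $M$ has $d$ continuous vector fields that are linearly independent at every point.
\item Suppose $M$ is compact, possibly with boundary, and $\fg$ is tangent to the boundary. If $\chi(M)\neq0$, then $\fg$ has a common zero.
\item Suppose $M$ has no boundary and $X$ is an analytic vector field that commutes with $\fg$. Let $V$ be a relatively compact open set so that $X$ has no zeros on $\partial V$ and has nonzero index in $V$. Then $X$ and $\fg$ have a common zero in $V$.
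\end{enumerate}
\end{thmB}

\section{Vector fields}\label{sec:fields}

\begin{proof}[Proof of Theorem B]
For (1), take $f=\id$, so that $F=M$. In Definition \ref{def:partial} let $w$ take values in $V_d$ and omit condition (i). That condition was only used for frames centered outside $F$, and there are none. We start from the partial solution with $Z=J_0^k$ and $\Omega=\emptyset$.

The target of $w$ enters \S\S\ref{sec:stratum}--\ref{sec:extension} only through Lemma \ref{lem:extend}. This lemma applies with the given $d$, since the vectors $s^i(0)$ span at least $d$ dimensions. So there is a partial solution with empty singular set. As in Lemma \ref{lem:done}, $\iota\,w(j^k(p_\iota),\ep)$ is then a field of $d$ independent vectors for small $\ep$.

For closed manifolds, (2) follows from (1) with $d=1$ and the Poincar\'e--Hopf theorem. In general, suppose $\fg$ has no common zero. Then $\chi(\partial M)=0$. Give the double $DM$ the analytic structure in which a boundary chart $(x',x_n)$, $x_n\geq0$, is replaced by $(x',t)$ with $x_n=t^2$. The normal component of a vector field tangent to the boundary is $x_nh\,\partial/\partial x_n$ with $h$ analytic, and this lifts to $\frac12th\,\partial/\partial t$. So $\fg$ lifts to a Lie algebra of analytic vector fields on $DM$ with no common zero. Therefore $0=\chi(DM)=2\chi(M)-\chi(\partial M)$, and $\chi(M)=0$.

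For (3), let $f\colon V\to M$ be the time $t$ map of the flow of $X$, where $t>0$ is small. It is analytic and commutes with $\fg$. In local coordinates
\[|f(y)-y-tX(y)|=O\bigl(t^2|X(y)|\bigr),\]
uniformly on $\overline V$. So the fixed points of $f$ are the zeros of $X$ in $V$, and the index of $f$ agrees up to sign with that of $X$. Now apply Theorem A.
\end{proof}

Taking $\fg$ to be spanned by one vector field in (3) gives Bonatti's theorem in all dimensions. Here are two further consequences.

\begin{cor}
Every analytic action of a supersolvable group on a closed ball or an even dimensional sphere has a fixed point. On $S^{4j+1}$ it has an orbit of dimension at most one.
\end{cor}

\begin{proof}
The first statement follows from (2). The second follows from (1), since $S^{4j+1}$ does not have two independent vector fields \cite{Adams}.
\end{proof}

\begin{cor}
An analytic action of a connected semisimple Lie group with finite center on a compact manifold with nonzero Euler characteristic has a compact orbit.
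\end{cor}

\begin{proof}
By the Iwasawa decomposition, the group is the product of a compact subgroup and a supersolvable subgroup. The orbit of a fixed point of the second factor is an orbit of the first.
\end{proof}

\section{Groups that are not supersolvable}\label{sec:sharp}

The converse in Theorem B uses only projective actions. Examples of this kind are well known; compare \cite{HW,Turiel}.

\begin{prop}\label{prop:sharp}
A connected Lie group $G$ that is not supersolvable acts analytically and without fixed points on $\R P^2$ or on a complex projective space.
\end{prop}

\begin{proof}
Let $\fg$ be the Lie algebra of $G$. If $\fg$ is not solvable, let $\mathfrak s$ be its quotient by the radical. Then $G$ acts on the projective space of $\mathfrak s\otimes\C$. A fixed point would be a one dimensional ideal in a semisimple Lie algebra.

Now suppose $\fg$ is solvable, and let $\fn=[\fg,\fg]$. Since $\fn$ is nilpotent, the weights of $\fg$ on $\fn\otimes\C$ are sums of weights on $(\fn/[\fn,\fn])\otimes\C$. If the latter were all real, $\fg$ would be supersolvable. So $\fg$ has a quotient $\fg'$ whose derived algebra is an abelian ideal $P\cong\C$ on which $\fg'$ acts through a weight $\lambda$ that is not real.

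Choose $H\in\fg'$ with $\lambda(H)\notin\R$. The generalized kernel of $\mathrm{ad}\,H$ is a subalgebra complementary to $P$. So $\fg'$ acts on $\C$ by complex affine vector fields, with $P$ acting by translations and $H$ by multiplication by $\lambda(H)$.

This integrates to an affine action of the universal cover of $G$. The center acts trivially, since it commutes with all translations and with the flow of $H$. So $G$ acts, and the action extends to $\R P^2$. The translations fix no point of the plane, and the flow of $H$ fixes no point at infinity.
\end{proof}

\section{Nielsen numbers}\label{sec:nielsen}

Let $f$ be a self map of a closed manifold $M$. Its fixed point set is partitioned into finitely many {\bf fixed point classes}, each open and closed in $\Fix(f)$. A class is {\bf essential} if its index is nonzero, and the {\bf Nielsen number} $N(f)$ counts the essential classes \cite{Brown}. The indices of the classes are the coefficients of the Reidemeister trace $R(f)$, and their sum is the Lefschetz number.

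\begin{thm}
Suppose a supersolvable group $G$ acts analytically on a closed manifold $M$ and $f\colon M\to M$ is analytic and equivariant. For each $j\geq1$, every essential fixed point class of $f^j$ meets $M^G$. In particular, $N(f^j)$ is at most the number of components of $\Fix(f^j)\cap M^G$. If $M^G$ is empty, then $R(f^j)=0$ for all $j$ and $f$ is a uniform limit of maps without fixed points.
\end{thm}

\begin{proof}
Restrict $f^j$ to an open set whose fixed points are exactly the points of one class. If the class does not meet $M^G$, its index is zero by Theorem A. A connected subset of $\Fix(f^j)$ lies in a single class, which gives the bound. The last claim is Theorem A with $U=M$.
\end{proof}

This is the version of Theorem A in the introduction. It shows, for example, that an analytic map whose iterates have unbounded Nielsen numbers cannot commute with an analytic vector field that has only finitely many zeros.

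\end{document}
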